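# Duflo's conjecture for minimal parabolic subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Duflo's conjecture for the restriction of any discrete series of a simple linear Lie group to a minimal parabolic subgroup. We also determine the branching law: its multiplicities are limits of $K$-multiplicities along strongly orthogonal noncompact roots.

## 1. Known and new results

Let $G$ be a connected noncompact simple linear Lie group with a compact Cartan subgroup. Let $K$ be a maximal compact subgroup and $P=MAN$ a minimal parabolic subgroup, with Lie algebra $\mathfrak p$. Hilbert spaces are separable. A unitary representation is *admissible* if it is a direct sum of irreducibles with finite multiplicities.

Let $\pi$ be a discrete series of $G$ with coadjoint orbit $\mathcal O$. For an algebraic subgroup $L$, let $q:\mathcal O\to\mathfrak l^*$ be the restriction map. A linear form is *strongly regular* if its stabilizer has minimal dimension and, subject to this, a reductive part of maximal dimension. The map $q$ is *weakly proper* if every compact set of strongly regular elements of $q(\mathcal O)$ has compact preimage.

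**Duflo's conjecture** (see [L1], [LOY]).

1. $\pi|_L$ is admissible if and only if $q$ is weakly proper.
2. In that case each summand is attached to a strongly regular orbit $\Omega\subset q(\mathcal O)$.
3. Its multiplicity is given by quantizing the reduced space $q^{-1}(\Omega)/L$.

**Previous results.** Rossi and Vergne [RV] decomposed holomorphic discrete series under $P$. Liu proved the conjecture for $SU(2,1)$ with $L=P$ or $AN$ [L1], and for Hermitian $G$ with $L=AN$ [L2]. Liu, Oshima and Yu [LOY] proved it for $Spin(n,1)$ with $L=P$, and decomposed all irreducible unitary representations of that group. For reductive $L$ see [DVa], [P1], [P2]; for an analogue concerning mirabolic subgroups see [LY]. To my knowledge, the case $L=P$ was open for every other group of real rank one and every group of higher rank.

We settle it for all $G$.

**Theorem A.** *Let $\pi$ be a discrete series of $G$ and let $q:\mathcal O\to\mathfrak p^*$ be the restriction map.*

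1. *The following are equivalent: (a) $\pi|_P$ is admissible; (b) $q$ is weakly proper; (c) almost every fibre of $q$ is compact.*
2. *Admissible or not, $\pi|_P$ is a direct sum of discrete series of $P$. The orbit of each summand is strongly regular and lies in $q(\mathcal O)$.*
3. *Suppose $\pi|_P$ is admissible, and let $\tau$ be a discrete series of $P$ with orbit $\Omega$. If $\Omega$ lies in the interior of $q(\mathcal O)$, the multiplicity of $\tau$ is the $\mathrm{Spin}^c$ index of $q^{-1}(\Omega)/P$, as defined in §5.4. Otherwise it is zero.*

In §2 we label the discrete series of $P$ as $\tau(\psi,\nu)$. Here $\psi$ runs over a finite set, and $\nu$ is a character of a maximal torus $T\subset K$, taken modulo strongly orthogonal noncompact roots $\gamma_1,\dots,\gamma_r$ depending on $\psi$. Write $[\pi|_K:\nu]$ for the multiplicity of the $K$-type of highest weight $\nu$.

**Theorem B.** *For every unitary representation $\pi$ of $G$,*
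$$\dim\operatorname{Hom}_P(\tau(\psi,\nu),\pi)=\lim_{n_r\to\infty}\cdots\lim_{n_1\to\infty}\,[\pi|_K:\nu+n_1\gamma_1+\dots+n_r\gamma_r].$$
*Each limit is that of an eventually nondecreasing sequence in $\mathbb N\cup\{\infty\}$.*

With Blattner's formula, this determines $\pi|_P$ for every discrete series. Section 6 treats all irreducible unitary representations in real rank one, and extends the case $L=AN$ to all $G$. We do not address other subgroups $L$.

The idea is to contract $K$ towards $P$, one root at a time, both on representations (§3) and on Hamiltonian spaces (§4). The contraction of $K$ to $MN$ in rank one goes back to [DR]. An appendix of [LOY] shows, for $Spin(n,1)$, that the $K$-types determine the restriction to $MN$.

## 2. The cascade

This section is standard structure theory and Mackey theory, organized along Kostant's cascade of roots; compare [Wo].

### 2.1. One step

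In §§2.1, 3 and 4 we allow $G$ to be any noncompact group in the following class $\mathcal C$. Its members are the finite covers of linear reductive groups that have a compact Cartan subgroup and are generated by their identity component and a finite central subgroup $\Gamma$. Write $\mathfrak g=\mathfrak k\oplus\mathfrak s$, with Cartan involution $\theta$.

Let $\beta$ be the highest restricted root of a noncompact simple factor. Choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $e\in\mathfrak g_\beta$ and $f=-\theta e$. Fix an invariant form $B$, positive on $\mathfrak s$ and negative on $\mathfrak k$, with $B(e,f)=1$. Let $\mathfrak g(j)$, $|j|\le2$, be the eigenspaces of $\operatorname{ad}h$. Put
$$\psi=B(f,\cdot),\qquad \mathfrak z=\mathfrak g(2)=\mathfrak g_\beta,\qquad d=\dim\mathfrak z,\qquad \mathfrak z_0=\mathfrak z\cap\ker\psi,$$
$$\mathfrak u=\mathfrak g(1)\oplus\mathfrak z,\qquad \mathfrak c=[e,\mathfrak g]=\mathbb Rh\oplus[f,\mathfrak z_0]\oplus\mathfrak u .$$
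Here $[f,\mathfrak z_0]\subset\mathfrak m$. Let $a_t=\exp(-\frac12(\log t)h)$, so that $\operatorname{Ad}(a_t^{-1})=t^{j/2}$ on $\mathfrak g(j)$.

Let $G'$ be the centralizer of the triple. Primes on subgroups denote intersection with $G'$. The restricted roots of $G'$ are those orthogonal to $\beta$, the group $P'$ is a minimal parabolic of $G'$, and $\mathfrak p=\mathfrak p'\oplus\mathfrak c$.

The Cayley transform of the triple is
$$H=-i(e-f),\qquad E=\tfrac12(h+i(e+f)),\qquad F=\bar E .$$
In a unitary representation $H^*=H$ and $E^*=-F$. We have
$$\mathfrak k=\mathfrak k'\oplus\mathbb R(e-f)\oplus\mathfrak r,\qquad \mathfrak r=\{x+\theta x:x\in\mathfrak g(1)\oplus\mathfrak z_0\}\oplus[f,\mathfrak z_0].$$
Moreover $\mathfrak r_{\mathbb C}=\mathfrak k^+\oplus\overline{\mathfrak k^+}$, where $\mathfrak k^+=\mathfrak k^1\oplus\mathfrak k^2$ is the sum of the following eigenspaces of $\operatorname{ad}H$:
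$$\mathfrak k^1=\{x+\theta x:x\in\ell\},\qquad \ell=\{x\in\mathfrak g(1)_{\mathbb C}:i[f,x]=\theta x\},$$
$$\mathfrak k^2=\{z+\theta z+i[f,z]:z\in\mathfrak z_{0,\mathbb C}\}.$$
The space $\ell$ is Lagrangian for $\psi([\cdot,\cdot])$. It is positive, since $-i\psi([x,\bar x])=-B(\theta x,\bar x)$ on $\ell$.

The centralizer of $H$ in $K$ is connected modulo $\Gamma$. Hence $G'$ is generated by its identity component, $\Gamma$, and the central element $\exp(\pi(e-f))$. So $G'$ and its metaplectic cover $\tilde G'$, pulled back from $Mp(\mathfrak g(1))$, belong to $\mathcal C$.

Let $T$ be the product of $\Gamma$ and a maximal torus of $K$ with $e-f\in\mathfrak t$. Choose positive roots of $K$ making $H$ dominant. Then $E$ is a highest weight vector of $\mathfrak s_{\mathbb C}$, of norm one. Its weight $\gamma$ has kernel $T'$.

**Representations.** Let $U=\exp\mathfrak u$, $Z=\exp\mathfrak z$ and $Q=Z_G(h)U$. The groups $Q$ and $M\exp\mathbb Rh$ have the same one or two orbits on $\mathfrak z^*\setminus\{0\}$. The stabilizer of $\psi$ in $Q$ is $G'U$. Let $\omega$ be the oscillator representation of $\tilde G'\ltimes U$ with central character $e^{i\psi}$. Its *vacuum line* $\mathrm{vac}$ is the kernel of $\ell$.

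By the theorems of Mackey and Stone–von Neumann, the part of $\pi|_Q$ with $Z$-spectrum in the orbit of $\psi$ is
$$\operatorname{Ind}_{G'U}^Q(\omega\otimes J\pi)\tag{2.1}$$
for a unique genuine unitary representation $J\pi$ of $\tilde G'$. Its restriction to $P$ is $\operatorname{Ind}_{P'U}^P(\omega\otimes J\pi)$. The functor $\sigma\mapsto\operatorname{Ind}_{P'U}^P(\omega\otimes\sigma)$ is an equivalence from genuine unitary representations of $\tilde P'$ to unitary representations of $P$ with $Z$-spectrum in this orbit.

If $\pi$ is contained in a multiple of the regular representation, so is $J\pi$. Indeed, $L^2(G)|_Q$ is a multiple of $\operatorname{Ind}_U^QL^2(U)$, and $\operatorname{Ind}_U^{G'U}\omega=\omega\otimes L^2(\tilde G')_{\rm genuine}$.

**Coadjoint orbits.** Suppose $\eta\in\mathfrak p^*$ and $\eta|_{\mathfrak z}\in MA\cdot\psi$. Acting by $MA$, then by $\exp\mathfrak g(1)$, then by $Z$, we can make $\eta$ agree with $\psi$ on $\mathfrak z$, then on $\mathfrak u$, then on $\mathfrak c$. The remaining freedom is $P'$. Thus
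$$\{\eta\in\mathfrak p^*:\eta|_{\mathfrak z}\in MA\cdot\psi\}\cong P\times_{P'}(\psi+\mathfrak p'^*).\tag{2.2}$$

### 2.2. Iteration

Start with $G_0=G$ and put $G_j=G_{j-1}'$. After $r=\dim A$ steps, $G_r=K_r$ is compact. Objects chosen at step $j$ carry the index $j$, and now $\psi=\psi_1+\dots+\psi_r$. With the roots $\beta_j$ fixed, there are finitely many choices of $\psi$ up to $M$-conjugacy. Choose $T$ with all $e_j-f_j\in\mathfrak t$, and order its roots lexicographically, starting with $H_1,\dots,H_r$. Then $T_j=T\cap G_j$ is the common kernel of $\gamma_1,\dots,\gamma_j$.

Put $\pi_0=\pi$ and $\pi_j=J\pi_{j-1}$, a representation of a finite cover of $G_j$. Then $\mathrm{vac}_1\otimes\dots\otimes\mathrm{vac}_j\otimes\pi_j$ is a representation of $K_j$ itself. For $\nu\in\hat T$, let $m_j(\nu)$ be the multiplicity in it of the $K_j$-type of highest weight $\nu|_{T_j}$; it is zero if this weight is not dominant. Put
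$$\mu_j(\nu)=-i(\nu+\rho_K)|_{\mathfrak t_j}\in\mathfrak t_j^* .$$

For $\nu$ dominant for $K_r$, define
$$\tau(\psi,\nu)=\operatorname{Ind}_{K_rN}^P(\omega_1\otimes\dots\otimes\omega_r\otimes\sigma),$$
where $\mathrm{vac}_1\otimes\dots\otimes\mathrm{vac}_r\otimes\sigma$ is irreducible of highest weight $\nu|_{T_r}$. By §2.1 these are the discrete series of $P$, and
$$\dim\operatorname{Hom}_P(\tau(\psi,\nu),\pi)=m_r(\nu).\tag{2.3}$$

The line $\mathrm{vac}_j$ has weight minus half the sum of the roots in $\mathfrak k^1_j$. The roots in $\mathfrak k_j^2$ sum to zero on $\mathfrak t_j$. Hence $\sigma$ has infinitesimal character $i\mu_r(\nu)$. The induction above is therefore Duflo's construction [D] for the form $\psi+\mu_r(\nu)$, with admissibility datum the restriction of $e^{\nu+\rho_K}$.

Iterating (2.2) gives a dense open set
$$\bigsqcup_\psi P\times_{K_r}(\psi+\mathfrak k_r^*)\subset\mathfrak p^*.\tag{2.4}$$
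Its generic stabilizer is conjugate to $T_r$, so stabilizers of strongly regular forms consist of semisimple elements. For a form outside (2.4), the reduction stops at some step because the form vanishes on $\mathfrak z_j$. Its stabilizer then contains a conjugate of $\mathfrak z_j$. So the strongly regular forms are exactly the conjugates of the forms $\psi+\mu$ with $\mu\in\mathfrak k_r^*$ regular.

## 3. Limits of $K$-multiplicities

We return to the notation of §2.1. Fix $\nu\in\hat T$ dominant for $K'$. For $k=\nu(H)+2n$, put $\nu_k=\nu+n\gamma$, and let $V_k$ be the space of $K$-highest weight vectors of weight $\nu_k$ in $\pi$. Let $W$ be the space of $K'$-highest weight vectors of weight $\nu|_{T'}$ in $\mathrm{vac}\otimes J\pi$.

**Proposition 3.1.** *For any unitary representation $\pi$, the dimension of $V_k$ is nondecreasing for $k>0$ and tends to $\dim W$.*

This gives $m_j(\nu)=\lim_n m_{j-1}(\nu+n\gamma_j)$. With (2.3), it proves Theorem B.

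Both $V_k$ and $W$ commute with direct integrals. By monotone convergence we may assume $\pi$ irreducible. If $\pi$ has nonzero $Z$-fixed vectors, the chosen simple factor acts trivially by Moore's theorem, and both sides vanish. Assume it has none.

By (2.1), $\pi$ is then the space of $L^2$ sections of a Hilbert bundle over $\mathfrak z^*\setminus\{0\}$, for the measure $|\zeta|^{-d}d\zeta$. An element $z\in\mathfrak z$ acts by $i\zeta(z)$. The group $\exp\mathbb Rh$ identifies all fibres over $\mathbb R_{>0}\psi$ with $\omega\otimes J\pi$. By Sobolev's lemma on $M\exp\mathbb Rh$, smooth vectors are bounded continuous sections. Also, $G$-smooth vectors are dense among $Q$-smooth vectors.

### Step 1. The raising operator

The operator $E$ maps $V_k$ to $V_{k+2}$, and $\|Ev\|^2=\|Fv\|^2+k\|v\|^2$. This proves monotonicity. We claim that, for large $k$ and unit $v\in V_k$,
$$4\|Ev\|^2\le k^2+(d+1)k+C.\tag{3.1}$$

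Let $a=\dim\mathfrak k^1$. The Casimir operator of $G$ is scalar. So, summing over an orthonormal basis of $\mathfrak s_{\mathbb C}$,
$$\sum\|Xv\|^2=(\nu_k,\nu_k+2\rho_K)+O(1)=\tfrac12k^2+(\tfrac a2+d-1)k+O(1).$$

For a root $\alpha$ of $\mathfrak k^+$, take root vectors with $X_\alpha^*=X_{-\alpha}$ and $[X_\alpha,X_{-\alpha}]=\alpha^\vee$. Put $c_\alpha=\gamma(\alpha^\vee)>0$ and $Y_\alpha=[X_{-\alpha},E]$. Then $|Y_\alpha|^2=c_\alpha$, and
$$\langle Y_\alpha v,X_{-\alpha}Ev\rangle=c_\alpha\|Ev\|^2,\qquad \|X_{-\alpha}Ev\|^2=c_\alpha(k/2+O(1))\|Ev\|^2 .$$
By Cauchy–Schwarz, $\|Y_\alpha v\|^2/c_\alpha\ge(2/k+O(k^{-2}))\|Ev\|^2$.

The vectors $E$, $F$ and the $a+d-1$ vectors $Y_\alpha$ have distinct weights, so they are orthogonal. Therefore
$$\Big(2+\frac{2(a+d-1)}k+O(k^{-2})\Big)\|Ev\|^2\le\tfrac12k^2+(\tfrac a2+d)k+O(1),$$
which gives (3.1).

### Step 2. $\dim V_k\le\dim W$

We shall make sense of $\exp(F)v$. Fix a large $k$ and a unit vector $v\in V_k$. By (3.1),
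$$\|E^nv\|^2/n!^2\le C(n+1)^{k-1+(d-1)/2}.\tag{3.2}$$
For $s=\tanh\sigma\in[0,1)$ we can therefore define the smooth vector
$$u_s=(1-s^2)^{k/2}\,\pi(\exp\sigma h)\sum_{n\ge0}\frac{(-s)^n}{n!}E^nv .$$
The series is killed by $\mathfrak k^+$ and by $H+2sE-k$. In the complex adjoint group, $\exp\sigma h=\exp(sF)(\cosh\sigma)^H\exp(sE)$. Hence $u_s$ is killed by $\operatorname{Ad}(\exp sF)\mathfrak k^+$ and by $H+2sF-k$. Differentiation gives
$$(1-s^2)\,\partial_su_s=(F+s(H-k)+s^2F)u_s=(1-s^2)Fu_s .$$
So $2s\,\partial_s\langle u_s,v\rangle=\langle(k-H)u_s,v\rangle=0$, and
$$\langle u_s,v\rangle=1.\tag{3.3}$$

Next we bound $u_s$ as $s\to1$. The unit vector $v_n=E^nv/\|E^nv\|$ has the same diagonal matrix coefficient on $K$ as $v\otimes E^{\otimes n}$. For $m\in M$, let $\vartheta_m$ be the angle between $\operatorname{Ad}(m)e$ and $e$. Then
$$|\langle mv_n,v_n\rangle|\le|\langle \operatorname{Ad}(m)E,E\rangle|^n=\Big(\frac{1+\cos\vartheta_m}2\Big)^n .$$
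If $d>1$, the group $M$ is transitive on the unit sphere of $\mathfrak z$. So for every $d$ the integral of this function over $M$ is $O((n+1)^{-(d-1)/2})$. Schur's test gives
$$\int_M|\langle\varphi,mv_n\rangle|^2dm\le C(n+1)^{-(d-1)/2}\|\varphi\|^2 .$$
By Sobolev's lemma on $M$, there is a fixed $M$-Sobolev norm $\|\cdot\|_*$ such that
$$|\langle\varphi,v_n\rangle|^2\le C(n+1)^{-(d-1)/2}\|\varphi_n\|_*^2,$$
where $\varphi_n$ is the component of $\varphi$ of $K$-type $\nu_{k+2n}$. The group $\exp\mathbb Rh$ preserves this norm. Now (3.2) and Cauchy–Schwarz give
$$|\langle\varphi,u_s\rangle|^2\le C(1-s^2)^k\sum_ns^{2n}(n+1)^{k-1}\,\|\varphi\|_*^2\le C'\|\varphi\|_*^2 .$$

Take weak limits along a sequence $s\to1$, simultaneously for a basis of the finite-dimensional space $V_k$. This gives a linear map $v\mapsto u$ into the dual Sobolev space, injective by (3.3). The limit $u$ is $K'$-highest of weight $\nu|_{T'}$. It is killed by
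$$\operatorname{Ad}(\exp F)\mathfrak k^+=\ell\oplus\mathfrak z_{0,\mathbb C}\qquad\text{and}\qquad H+2F-k=h-2ie-k .$$

The Sobolev bound says that $u$ is a distribution on the unit sphere of $\mathfrak z^*$ with values in $L^2(dt/t)$ sections over the rays. Since $\mathfrak z_0u=0$, it is a sum of Dirac masses at $\pm\psi$, with coefficients $u_\pm(t)$ in $L^2(dt/t)$. On these two rays $h$ acts by $2t\partial_t$ and $e$ by $\pm it$. Hence
$$u_\pm(t)=t^{k/2}\exp(\mp t)\,w_\pm .$$
Square integrability forces $w_-=0$. The equation $\ell u=0$ and the $K'$-equivariance give $w_+\in W$. So $v\mapsto w_+$ embeds $V_k$ in $W$.

### Step 3. $\dim W\le\lim\dim V_k$

Suppose, for a contradiction, that there is an integer $p\le\dim W$ with $\dim V_k<p$ for all large $k$.

The values at $\psi$ of $G$-smooth vectors are dense in the fibre. The Gaussian formula for the vacuum projection gives a Schwartz function on $U$ that acts as this projection in the fibre at $t\psi$ for all $t\in[\frac14,4]$. Schwartz functions on $U$ preserve $G$-smooth vectors, and so does the projection to $K'$-highest vectors of a given weight. Hence there is a $p$-dimensional space $\Xi$ of $G$-smooth vectors, $K'$-highest of weight $\nu|_{T'}$, such that $\varphi(t\psi)\in W$ for $t\in[\frac14,4]$ and $\varphi\mapsto\varphi(\psi)$ is injective. All estimates below are uniform over $\varphi\in\Xi$ with $\|\varphi(\psi)\|=1$.

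Write $\zeta=(\zeta_0,t)$, with $\zeta_0=\zeta|_{\mathfrak z_0}$ and $t=\zeta(e)$. For a Schwartz function $g(y,t)$ supported in $\frac14\le t\le4$, put $g_R(\zeta)=R^{(d-1)/4}g(\sqrt R\,\zeta_0,t)$. For any smooth vector $\varphi$, dominated convergence gives
$$\|g_R\varphi\|^2\longrightarrow\iint|g(y,t)|^2\,\|\varphi(t\psi)\|^2\,t^{-d}\,dy\,dt\qquad(R\to\infty).\tag{3.4}$$

Write multiplication by $g_R$ as an integral over $Z$, and commute an element $X\in\mathfrak g$ past it. Each bracket with $\mathfrak z$ differentiates $g$ and costs a factor of at most $\sqrt R$. Thus $\|Xg_R\varphi\|$ is $O(R)$ for $X\in\mathfrak g(-2)$ and $O(\sqrt R)$ for $X\in\mathfrak g(-1)$. It is $O(1)$ for $X=h$, since the Euler vector field commutes with rescaling.

Now take $\varphi\in\Xi$ and $g(y,t)=\chi(t)\exp(-|y|^2/4t)$, with a cutoff $\chi$ equal to $1$ near $1$. For $x\in\ell$, (3.4) gives $xg_R\varphi=g_Rx\varphi\to0$.

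For $z\in\mathfrak z_0$ we have $[[f,z],e]=-2z$. Since $\operatorname{ad}[f,z]$ is skew on $\mathfrak z$, the commutator of $[f,z]$ with $g_R$, applied to $\varphi$, is $\sqrt R\,(2t\,\partial_zg)_R\varphi+O(1)$. Our Gaussian satisfies $y(z)g+2t\,\partial_zg=0$. Therefore
$$(Rz+i[f,z])\,g_R\varphi=O(1).$$

Put $v_R=\pi(a_R)g_R\varphi$. It is $K'$-highest of weight $\nu|_{T'}$. Since $2F-H=h-2if$, the preceding estimates give
$$\|Xv_R\|=o(\sqrt R)\quad(X\in\mathfrak k^+),\qquad\|(2F-H)v_R\|\le C.\tag{3.5}$$

Let $\mathrm{pr}_k$ be the projection to the $k$-eigenspace of $H$, and $\Pi_k$ the projection to $V_k$. We have $\operatorname{Ad}(a_R^{-1})H/R=-i(e-f/R^2)$. By Duhamel's formula, for each real $s$,
$$\big\|\big(\pi(\exp s(e-f/R^2))-\pi(\exp se)\big)g_R\varphi\big\|=O(1/R).$$
So the spectral measure of $H/R$ in $v_R$ converges weakly to the $t$-marginal of the measure in (3.4). That marginal has a continuous density, positive at $t=1$. Hence there is $c>0$ such that, for all small $\delta>0$,
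$$\liminf_{R\to\infty}\sum_{(1-\delta)R\le k\le R}\|\mathrm{pr}_kv_R\|^2\ge c\,\delta.\tag{3.6}$$

Every $K$-type occurring in $(\mathrm{pr}_k-\Pi_k)v_R$ has highest weight $\nu_k$ plus a sum of positive roots, at least one of them in $\mathfrak k^+$. Its Casimir eigenvalue exceeds that of $\nu_k$ by at least $k-C$. Consequently
$$(k-C)\|(\mathrm{pr}_k-\Pi_k)v_R\|^2\le C\sum_{\alpha\text{ in }\mathfrak k^+}\|X_\alpha\mathrm{pr}_kv_R\|^2 .$$
Summing over $k$ and using (3.5), we see that (3.6) also holds with $\Pi_k$ in place of $\mathrm{pr}_k$.

Let $R\to\infty$ through $\nu(H)+2\mathbb Z$. Since $\dim V_R<p$, for each $R$ we can choose a normalized $\varphi\in\Xi$ with $\Pi_Rv_R=0$. The inclusion $EV_k\subset V_{k+2}$ implies $\Pi_kF=\Pi_kF\Pi_{k+2}$. Hence (3.1) gives
$$k\|\Pi_kv_R\|\le(k+C)\|\Pi_{k+2}v_R\|+\|\Pi_k(2F-H)v_R\| .$$
Iterate this downwards from $R$, using (3.5) and Cauchy–Schwarz. For $(1-\delta)R\le k\le R$ we get $\|\Pi_kv_R\|\le C\sqrt{\delta/R}$, with $C$ independent of $\delta\le\frac12$. The sum of the squares is therefore at most $C\delta^2$. For small $\delta$ this contradicts (3.6). ∎

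## 4. The symplectic counterpart

Let $X$ be a Hamiltonian $G$-manifold with moment map $\Phi$, and put $\kappa=\Phi|_{\mathfrak k}$. If $\Phi(x)([\cdot,\cdot])$ is nondegenerate on a subspace of $\mathfrak g$, then fixing $\Phi$ on that subspace cuts out a symplectic submanifold transversally near $x$. This applies to the preimage of the Slodowy slice,
$$X'=\{x:\Phi(x)|_{\mathfrak c}=\psi|_{\mathfrak c}\}.$$
Indeed, the form pairs $\mathfrak z$ perfectly with $[f,\mathfrak z]$, vanishes on $\mathfrak z\times\mathfrak u$, and is nondegenerate on $\mathfrak g(1)$. So $X'$ is a Hamiltonian $G'$-manifold. Let $\kappa'$ be its $K'$-moment map.

Put $\varepsilon=-i\gamma/2\in\mathfrak t^*$, so that $\varepsilon(e-f)=1$. Fix $c>0$. For a sufficiently large $t_c$, define
$$\Sigma=\{x:\kappa(x)=\mu+t\varepsilon,\ \mu\in\mathfrak k'^*,\ |\mu|<c,\ t>t_c\},\qquad X'_{<c}=\{x\in X':|\kappa'(x)|<c\}.$$
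Let $X_t$ be the set of points of $\Sigma$ with the given value of $t$ at which $\Phi(h)=0$ and $\Phi(e+f)>0$. The group $T$ rotates the phase of $\Phi(E)$, with kernel $T'$. Thus
$$\Sigma\cap\{\Phi(E)\ne0\}=T\times_{T'}\bigcup_tX_t.\tag{4.1}$$

**Proposition 4.1.**

1. *There are $K'$-equivariant symplectic open embeddings $\iota_t:X_t\to X'_{<c}$ preserving $\mu$. Their images increase with $t$ and exhaust $X'_{<c}$.*
2. *If $\kappa$ is proper, each image is relatively compact in $X'$.*
3. *There is a vector field on $\Sigma$ that preserves $\mu$ and along which $\Phi(e+f)$ has positive derivative. In particular, (4.1) is dense and of full measure in $\Sigma$.*

*Proof.* **A Moser connection.** For $s\ge0$ define $j_s:\mathfrak c\to\mathfrak g$ to be the identity on $[f,\mathfrak z]$, and $j_sx=x+s^j\theta x$ for $x\in\mathfrak g(j)$, $j=1,2$. Consider
$$\mathcal X_s=\{x:\Phi(x)\circ j_s=\psi|_{\mathfrak c},\ \ \Phi(x)([\cdot,\cdot])\text{ is nondegenerate on }j_s\mathfrak c\}.$$
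This is a smooth family of symplectic submanifolds, with $\mathcal X_0=X'$. The vector $\partial_s$ has a unique lift whose $X$-component is the action of an element of $j_s\mathfrak c$. That element depends smoothly, and only, on $(\Phi(x),s)$.

The lift is symplectically orthogonal to $\mathcal X_s$. So parallel transport is symplectic wherever it is defined, and it is $K'$-equivariant. It preserves $\mu$ because $\psi([\mathfrak k',\mathfrak c])=0$. The issue is to show that it reaches $s=0$.

**The transport equation.** Let $\xi=\Phi(x)$ with $x\in\Sigma$, and put $b=\xi(e+f)$. Let $I$ be the complex structure on $\mathfrak r$ that equals $i$ on $\mathfrak k^+$. For $t_c$ large, $\xi([y,Iy])\ge C^{-1}t|y|^2$ on $\mathfrak r$. So there is a unique $Y=h+y$, with $y\in\mathfrak r$, such that $\xi([Y,\mathfrak r])=0$.

Since $[E,\mathfrak k^+]=0$, we have $[e+f,y]=[h,Iy]$. It follows that
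$$\xi([Y,\mathfrak k'])=0,\qquad\xi([Y,h])=0,\qquad\xi([Y,e-f])=2b,$$
$$\xi([Y,e+f])=2t+\xi([y,Iy])\ge2t.\tag{4.2}$$
This proves assertion 3. It also shows that the form is nondegenerate on $j_1\mathfrak c=\mathbb Rh\oplus\mathbb R(e-f)\oplus\mathfrak r$ when $b>0$. Hence $a_t^{-1}X_t$ is an open subset of $\mathcal X_{1/t}$. In terms of $X_t$, parallel transport is governed by
$$\frac{d\xi}{dt}=\frac1{2b}\,\xi([Y,\cdot]).$$

**Estimates.** By (4.2), $b^2-t^2$ is nondecreasing. Let $\xi_\perp$ be the restriction of $\xi$ to the orthogonal complement of $h$ and $e+f$ in $\mathfrak s$. The trajectory stays in one coadjoint orbit, so
$$B(\xi,\xi)=\tfrac12(b^2-t^2)+|\xi_\perp|^2-|\mu|^2$$
is constant. Therefore the trajectory exists for all larger $t$, the component $\xi_\perp$ is bounded, and $b=t+O(1/t)$.

Define $w_j(x)=\xi(x-\theta x)$, for $x\in\mathfrak g(1)$ if $j=1$ and for $x\in\mathfrak z_0$ if $j=2$. Put $|w|=|w_1|+|w_2|$, a bounded quantity. The definition of $Y$ gives
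$$\xi([y,x+\theta x])=-j\,w_j(x),\qquad y=O(|w|/t).$$
We have $\xi=\frac b2B(e+f,\cdot)+O(1)$ on $\mathfrak s$, and $\xi=-\frac t2B(e-f,\cdot)+O(1)$ on $\mathfrak k$. The identity $[x-\theta x,e+f]=-[x+\theta x,e-f]$ then yields
$$\xi([y,x-\theta x])=\frac bt\,\xi([y,x+\theta x])+O(|y|).$$
Also $[h,x-\theta x]\in\mathfrak r$. Consequently
$$\frac{dw_j}{dt}=-\frac j{2t}\,w_j+O(|w|/t^2).$$
Integration gives $w_1=O(t^{-1/2})$ and $w_2=O(t^{-1}\log t)$. Substituting these bounds back gives $w_2=O(1/t)$.

Now put $\eta=a_t^{-1}\xi$. For $x$ as above,
$$\eta(\theta x)=-\tfrac12t^{j/2}w_j(x),\qquad\eta(x)=\tfrac12t^{-j/2}w_j(x).$$
Moreover $\eta(f)=t(b-t)/2$ and $\eta(e)=(b+t)/2t$. On $\mathfrak g(0)$, $\eta$ equals $\xi$, which is bounded there. So $\eta$ stays bounded as $s=1/t\to0$.

Every limit point of $\eta$ agrees with $\psi$ on $\mathfrak c$, and the generator of the transport is smooth near such points. The generator is therefore bounded, and the trajectory extends to $s=0$. This defines $\iota_t$.

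The images increase because $X_t$ flows into $X_{t'}$ for $t'>t$. Every point of $X'_{<c}$ can be transported to small $s>0$, where $b>0$. So the images exhaust $X'_{<c}$.

Finally, if $\kappa$ is proper, then $X_t$ is relatively compact in $X$. The estimates are then uniform over $X_t$ from time $t+1$ onwards, so $\Phi(\iota_tX_t)$ is bounded. As $\Phi$ is proper and $X'$ is closed, assertion 2 follows. ∎

Suppose $K$ acts locally freely almost everywhere on $X$. Let $D_X$ be the Duistermaat–Heckman density on the open chamber $\mathfrak t_+^*$, that is, the density of the push-forward of the Liouville measure of $\kappa^{-1}(\mathfrak t_+^*)$. It may take the value $\infty$. *Piecewise polynomial* will mean polynomial on each cell of a finite arrangement of affine hyperplanes.

**Corollary 4.2.** *Assume that $K$ and $K'$ act locally freely almost everywhere on $X$ and $X'$, that $\kappa$ is proper, and that $D_X$ is piecewise polynomial. Then, for a constant $c_0>0$ and almost every $\mu$,*
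$$D_{X'}(\mu)=c_0\lim_{t\to\infty}D_X(\mu+t\varepsilon).\tag{4.3}$$
*If $D_{X'}$ is finite almost everywhere, then $\kappa'$ is proper and $D_{X'}$ is piecewise polynomial. In that case, for each $c$ and all large $t$, the map $\iota_t$ is onto $X'_{<c}$, and*
$$\kappa^{-1}(\mu+t\varepsilon)\cong T\times_{T'}\kappa'^{-1}(\mu)\qquad(\mu\in\mathfrak t'^*,\ |\mu|<c).\tag{4.4}$$

*Proof.* By (4.1), Proposition 4.1(3) and Fubini's theorem, $X_t$ has density $c_0D_X(\cdot+t\varepsilon)$ for almost every $t$. Proposition 4.1(1) and monotone convergence give (4.3).

There is a $t_1$ such that the half-lines $\mu+t\varepsilon$, with $|\mu|<c$ and $t>t_1$, cross no wall of the arrangement. Along them $D_X$ is a polynomial in $t$. If the limit is finite, this polynomial is constant. Then $D_{X'}$ is piecewise polynomial, and for large $t$ the sets $\iota_tX_t$ and $X'_{<c}$ have the same finite volume. So $\iota_tX_t$ is dense in $X'_{<c}$, which is relatively compact by Proposition 4.1(2). As $c$ is arbitrary, $\kappa'$ is proper.

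By compactness and exhaustion, applied with $c+1$, the map $\iota_t$ is onto $X'_{<c}$ for $t$ greater than some $t_2$. Over the region $|\mu|<c$, $t>t_2$, the set (4.1) is then proper over $(\mu,t)$. It is therefore closed in that part of $\Sigma$. Being dense, it is all of it. This proves (4.4). ∎

## 5. Proof of Theorem A

Let $\pi$ be a discrete series, with orbit $\mathcal O=G\lambda$. For each $\psi$, put $\mathcal O_0=\mathcal O$ and $\mathcal O_j=\mathcal O_{j-1}'$. Thus
$$\mathcal O_j=\{\xi\in\mathcal O:\xi=\psi\text{ on }\mathfrak c_1\oplus\dots\oplus\mathfrak c_j\}.$$
Let $\Phi_j$ and $\kappa_j$ be its moment maps for $G_j$ and $K_j$, and let $D_j$ be its density. The map $\kappa_0$ is proper because $B(\xi,\xi)$ is constant on $\mathcal O$. Over the component $\psi$ of (2.4), the map $q$ is
$$\mathrm{id}\times\kappa_r:\ P\times_{K_r}\mathcal O_r\longrightarrow P\times_{K_r}\mathfrak k_r^*.\tag{5.1}$$

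### 5.1. Results used

**(F1)** (Duflo; [L1, Théorème 9.1 and Lemme 9.2].) For a proper subalgebra $\mathfrak l\subset\mathfrak g$, almost every $\xi\in\mathcal O$ satisfies $\mathfrak g(\xi)\cap\mathfrak l=0$.

Apply this to $\mathfrak k$ and to the parabolic subalgebras $\mathfrak p+\mathfrak g_j$, $j\ge1$, whose orbits are transversal to $\mathcal O_j$. It shows that $K$ acts locally freely almost everywhere on $\mathcal O$, and that $G_j$ does so on $\mathcal O_j$ for $j\ge1$.

**(F2)** ([DHV], [HS].) View the noncompact roots $\alpha$ that are positive for $\lambda$ as elements of $\mathfrak t^*$. Up to a constant, $D_0$ is the antisymmetrization under the Weyl group of $K$ of the convolution of $\delta_\lambda$ with the Lebesgue measures on the rays $\mathbb R_{\ge0}\alpha$. Blattner's formula says that replacing each ray measure by $\sum_{n\ge0}\delta_{(n+1/2)\alpha}$ gives the antisymmetrization of $\sum_\nu m_0(\nu)\delta_{\mu_0(\nu)}$.

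So $D_0$ is piecewise polynomial. Moreover, as in [DVe], the first measure is the second convolved with the uniform measures on the segments $[-\alpha/2,\alpha/2]$. The noncompact roots span $\mathfrak t^*$, so the convolution of these uniform measures is a bounded function of compact support. This proves the case $j=0$ of the inequality
$$D_j(\mu)\le C\sum_{\nu\in\hat T_j,\ |\mu_j(\nu)-\mu|\le C}m_j(\nu).\tag{5.2}$$

**(F3)** (Paradan [P1, main theorem].) The multiplicity $m_0(\nu)$ vanishes unless $\mu_0(\nu)$ lies in the interior of $\kappa_0(\mathcal O)$. In that case it is the $\mathrm{Spin}^c$ index of $\kappa_0^{-1}(\mu)/T$ for any regular value $\mu\in\mathfrak t^*$ close enough to $\mu_0(\nu)$. The $\mathrm{Spin}^c$ structure is recalled in §5.4.

**(F4)** (Harish-Chandra; see [Wa, Chapter 7].) For a group in $\mathcal C$, each $K$-type occurs in only finitely many discrete series. Also, the Liouville measures of the regular elliptic orbits are uniformly bounded on each compact subset of $\mathfrak g^*$.

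### 5.2. Assertion 2

By §2.1, each $\pi_j$ lies in a multiple of a regular representation. So it has no nonzero vectors fixed by $Z_{j+1}$. Hence $\pi|_P$ is the direct sum of the $\tau(\psi,\nu)$, with multiplicities $m_r(\nu)$.

We claim that $m_j(\nu)\ne0$ implies $\mu_j(\nu)\in\kappa_j(\mathcal O_j)$. For $j=0$ this follows from (F3). For $j>0$, Proposition 3.1 and induction show that $\mu_j(\nu)+t\varepsilon_j\in\kappa_{j-1}(\mathcal O_{j-1})$ for arbitrarily large $t$. By Proposition 4.1(3), a point of this fibre can be moved into the set (4.1) without changing $\mu$. Proposition 4.1(1) then proves the claim.

The case $j=r$, together with §2.2, proves assertion 2.

### 5.3. Properness

Consider the further condition

(d) *for every $\psi$ and every $j$, the map $\kappa_j$ is proper and $D_j$ is piecewise polynomial.*

By (5.1), (d) implies (b). Clearly (b) implies (c). To prove (d) by induction on $j$, it suffices by Corollary 4.2 to show at each step that $D_j$ is finite almost everywhere.

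**(a) implies (d).** By the equivalence in §2.1, the restriction of $\pi_j$ to a minimal parabolic subgroup is admissible. Hence $\pi_j$ is itself a direct sum of irreducibles with finite multiplicities [Ko, Theorem 1.2]. These irreducibles are discrete series. By (F4), every $m_j(\nu)$ is finite. This use of (F4) follows Duflo and Vargas.

Suppose (5.2) holds for $j-1$. Evaluate it at $\mu+t\varepsilon_j$ with $t$ large. Each term satisfies $m_{j-1}(\nu)\le m_j(\nu)$ by Proposition 3.1, and each restriction $\nu|_{T_j}$ occurs a bounded number of times. By (4.3), inequality (5.2) holds for $j$. Thus $D_j$ is finite.

**(c) implies (d).** Let $j\ge1$. The fibre of $\Phi_j$ over $\eta$ is a closed subset of the fibre of $q$ over $\psi_1+\dots+\psi_j+\eta|_{\mathfrak p_j}$. By (2.2) and the equivariance of $q$, almost every fibre of $\Phi_j$ is compact.

The group $G$ acts properly on $\mathcal O$. So any $\eta$ with nonempty compact fibre has compact stabilizer in $G_j$. By (F1), $\Phi_j$ is a submersion almost everywhere. Hence almost every point of $\mathcal O_j$ maps to a regular elliptic element. The push-forward of the Liouville measure of $\mathcal O_j$ is therefore
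$$\int_{\mathfrak t_j^*}D(\eta)\,\mathrm{Liouv}_{G_j\eta}\,d\eta,$$
where $D$ is, up to a constant, the Duistermaat–Heckman density of the Hamiltonian $T_j$-manifold $\Phi_j^{-1}(\mathfrak t^*_{j,\rm reg})$.

The moment map of this last manifold is semialgebraic. By Sard's theorem and Hardt's triviality theorem [Ha], it is a locally trivial submersion outside a closed, nowhere dense semialgebraic set of values. There its fibres are compact, so it is proper. The complement of the exceptional set has finitely many components, and $D$ is polynomial on each of them [DH]. So $D$ is bounded on bounded sets.

On the orbit $G_j\eta$ we have $|\xi_{\mathfrak k_j}|^2-|\xi_{\mathfrak s_j}|^2=|\eta|^2$. The condition $|\xi_{\mathfrak k_j}|\le c$ therefore bounds both $\eta$ and $\xi$. By (F4), the set $\{|\kappa_j|\le c\}$ has finite volume. Thus $D_j$ is finite almost everywhere.

### 5.4. The index formula, and (d) implies (a)

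Let $\mathbb S=G\times_T(S(\mathfrak g/\mathfrak t)\otimes e^{i\lambda})$ be the spinor bundle of $\mathcal O$, where $S(\cdot)$ denotes the spinor module.

Assume (d). Let $\mu$ be a regular value of $\kappa_j$ in the open chamber of $\mathfrak t_j^*$. The compact manifold $\mathcal Z_j(\mu)=\kappa_j^{-1}(\mu)$ is cut out transversally in $\mathcal O$ by fixing $\xi$ on
$$\mathfrak h_j=\mathfrak k_j\oplus\mathfrak c_1\oplus\dots\oplus\mathfrak c_j .$$
These equations and the $T_j$-action split $T\mathcal O|_{\mathcal Z_j}$ into the pull-back of $T(\mathcal Z_j/T_j)$ and the trivial bundle with fibre $\mathfrak t_j\oplus\mathfrak h_j^*$. As a $T_j$-module, this fibre is $\mathfrak t\oplus\mathfrak k^*$. Hence $S(\mathfrak t_j\oplus\mathfrak h_j^*)\otimes e^{\nu+\rho_K}$ is a representation of $T_j$, and
$$\operatorname{Hom}_{\mathrm{Cl}(\mathfrak t_j\oplus\mathfrak h_j^*)}\big(S(\mathfrak t_j\oplus\mathfrak h_j^*)\otimes e^{\nu+\rho_K},\ \mathbb S|_{\mathcal Z_j}\big)\big/T_j$$
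is a spinor bundle on the orbifold $\mathcal Z_j(\mu)/T_j$. Grade it by the symplectic orientation, and let $\operatorname{ind}_j(\nu;\mu)$ be the index of its Dirac operator.

For $j=0$ this is the index in (F3). For $j=r$ we have $\mathfrak h_r=\mathfrak p$, and the orbifold is $q^{-1}(P(\psi+\mu))/P$. The construction then uses only $\mathbb S$, the map $q$ and Duflo's admissibility datum. The $\mathrm{Spin}^c$ index in Theorem A is $\operatorname{ind}_r(\nu;\mu)$ for a regular value $\mu$ close to $\mu_r(\nu)$. This is the usual shift desingularization.

**Claim.** *For $\nu$ dominant for $K_j$, the multiplicity $m_j(\nu)$ vanishes unless $\mu_j(\nu)$ is interior to $\kappa_j(\mathcal O_j)$. In that case it equals $\operatorname{ind}_j(\nu;\mu)$ for all regular values $\mu$ close enough to $\mu_j(\nu)$.*

For $j=0$ this is (F3). For $j>0$, write $\mu_{j-1}(\nu+n\gamma_j)=\mu_j(\nu)+t\varepsilon_j$ with $n$ large. By (4.4), this point is interior to $\kappa_{j-1}(\mathcal O_{j-1})$ exactly when $\mu_j(\nu)$ is interior to $\kappa_j(\mathcal O_j)$. Also, for $\mu$ near $\mu_j(\nu)$, the values $\mu$ and $\mu+t\varepsilon_j$ are regular together, and there is a symplectomorphism
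$$\mathcal Z_{j-1}(\mu+t\varepsilon_j)/T_{j-1}\cong\mathcal Z_j(\mu)/T_j .$$

The spinor bundles correspond as well. The levels $\mu$ in the manifolds $\mathcal X_s$, $0\le s\le1/t$, form an equivariant isotopy of compact submanifolds. Their normal bundles are framed continuously by the defining equations. Continue this isotopy by a path from $1$ to $a_t$ in $\exp\mathbb Rh_j$.

At the end, the equations are those of $\mathcal Z_{j-1}(\mu+t\varepsilon_j)$ together with $\xi(h_j)=0$. This last equation is transversal to the action of $e_j-f_j$, so it accounts for the extra direction in $\mathfrak t_{j-1}$. Homotopy invariance of the index gives
$$\operatorname{ind}_{j-1}(\nu+n\gamma_j;\mu+t\varepsilon_j)=\operatorname{ind}_j(\nu;\mu).$$

For any two large values of $n$, we can choose one $\mu$ close enough for both. By induction, $m_{j-1}(\nu+n\gamma_j)$ is thus independent of large $n$ and equal to this index. Proposition 3.1 proves the claim.

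The case $j=r$ shows that all multiplicities are finite, so (d) implies (a). It also gives assertion 3. This completes the proof of Theorem A. ∎

## 6. Consequences

**Corollary 6.1.** *Duflo's conjecture holds for $L=AN$ and every $G$ as in §1. If $G$ is not Hermitian, then $\pi|_{AN}$ is never admissible and $\mathcal O\to(\mathfrak a+\mathfrak n)^*$ is never weakly proper.*

*Proof.* The Hermitian case is [L2]. We show that admissibility implies weak properness, and that weak properness forces $G$ to be Hermitian.

Suppose $\pi|_{AN}$ is admissible. Its summands are square integrable, so $AN$ has an open coadjoint orbit. This means that all $d_j=1$ (see [L2, §4]). Each $\tau(\psi,\nu)|_{AN}$ then contains the irreducible representation $\operatorname{Ind}_N^{AN}(\omega_1\otimes\dots\otimes\omega_r)$. So $\pi|_P$ has finite length. By (5.2), $D_r$ has bounded support. Since $\kappa_r$ is proper, $\mathcal O_r$ is compact. Over the open orbit $AN\psi$, the moment map is the projection $AN\times\mathcal O_r\to AN$. Hence it is weakly proper.

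Suppose the moment map is weakly proper. By (F1), its image contains strongly regular points. Their stabilizers in $AN$ are compact, hence trivial, so $AN$ has open orbits. By [L1, Théorème 5.3], the image is a single open orbit. Thus $\xi(e_1)$ has constant nonzero sign on $\mathcal O$. The barycentre of $K\lambda$ is then a nonzero $K$-fixed vector, so $G$ is Hermitian. ∎

**Corollary 6.2.** *Let $G$ have real rank one; this includes $SU(n,1)$, $Sp(n,1)$ and $F_{4(-20)}$. Every nontrivial irreducible unitary representation $\pi$ satisfies*
$$\pi|_P\cong\bigoplus_{\psi}\ \bigoplus_{\nu\bmod\gamma}\Big(\lim_{n\to\infty}[\pi|_K:\nu+n\gamma]\Big)\,\tau(\psi,\nu),$$
*and the multiplicities are bounded.*

*Proof.* By Moore's theorem, $\pi$ has no nonzero $Z$-fixed vectors. So Theorem B gives the whole restriction. In rank one, $K/M$ is spherical, by a theorem of Kostant. Hence each principal series has bounded $K$-multiplicities. The subrepresentation theorem gives the same for $\pi$. ∎

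**Example: $SU(n,1)$.** Take a discrete series with Harish-Chandra parameter $(\lambda_1>\dots>\lambda_n;\lambda_{n+1})$, where exactly $a$ of the first $n$ entries exceed $\lambda_{n+1}$. Its $K$-types have multiplicity one. Their infinitesimal characters $(x_i)$ are given by $\sum x_i=\sum\lambda_i$, by $x_i\in\lambda_i+\frac12+\mathbb Z$ for $i\le n$, and by
$$x_1>\lambda_1>\dots>x_a>\lambda_a,\qquad\lambda_{a+1}>x_{a+1}>\dots>\lambda_n>x_n .$$
The two limits in Theorem B are $x_1\to+\infty$ and $x_n\to-\infty$. So $\pi|_P$ is multiplicity free. Its summands are indexed by the tuples $(x_2,\dots,x_n)$ if $a>0$, and by the tuples $(x_1,\dots,x_{n-1})$ if $a<n$, that satisfy the remaining inequalities. For $n=2$ this recovers Proposition 6.4 and Théorème 6.10 of [L1].

**Example: higher rank.** Admissibility is not confined to rank one and holomorphic discrete series. Let $G=SO_0(2m,2)$ with $m\ge2$, and take a Harish-Chandra parameter with $\lambda_1>\dots>\lambda_m>|\lambda_{m+1}|$. This discrete series is neither holomorphic nor antiholomorphic.

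Its positive noncompact root spaces form the module $\mathbb C^m\otimes\mathbb C^2$ of the Levi subgroup $U(m)\times SO(2)$ of $K$. The symmetric algebra of this module is multiplicity free, by the Cauchy formula. Blattner's formula writes each $K$-multiplicity as an alternating sum, of fixed length, of multiplicities in the tensor product of this algebra with a fixed finite-dimensional module. So the $K$-multiplicities are bounded. By Theorems A and B, $\pi|_P$ is admissible and $q$ is weakly proper.
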